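\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\eps}{\varepsilon}
\newcommand{\avol}{\widehat{\vol}}
\numberwithin{equation}{section}

\begin{document}

\title[Torsion primes and the degree of the $j$-invariant]{Torsion primes of elliptic curves with $j$-invariant of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over a number field of degree $d$ with a rational point of prime order $p$, and let $d_0$ be the degree of $j(E)$. We prove that $p\ll_\eps\max\{d\log 2d,\,(dd_0^3)^{1/2+\eps}\}$. In particular $p\ll_\eps d\log 2d$ whenever $d_0\le d^{1/3-\eps}$, which is best possible apart from the logarithm. The proof rests on a height bound for points of degree up to $p^{1/2-\eps}$ on $X_0(p)$.
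\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field $K$, and suppose that the finite group $E(K)_{tors}$ contains a point of prime order $p$. Two degrees are attached to this situation,
\[ d=[K:\Q]\qquad\text{and}\qquad d_0=[\Q(j(E)):\Q]. \]
It is expected that $p$ is bounded by a linear function of $d$. The following is known.

\begin{enumerate}
\item For arbitrary $E$, Merel \cite{Mer} bounded $p$ in terms of $d$, and Oesterl\'e proved that $p\le(1+3^{d/2})^2$ (see \cite{DKSS}). Yap \cite{Yap} recently gave another proof of Merel's theorem. Curves with $j=0$ attain $p=3d+1$ for infinitely many $d$ \cite{CCS}. Derickx and Stoll \cite{DS} showed that $p\le 3d+1$ for large $d$, assuming conjectures on the analytic ranks of newforms.

\item If $j(E)$ is an algebraic integer, then $p\ll d\log 2d$, by a theorem of Hindry and Silverman \cite{HS99}.

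\item If $d_0=1$, a linear bound follows from work of Lozano-Robledo \cite{LR}. Gu\v{z}vi\'c \cite{Guz} determined the possible orders of torsion points when $d_0=1$ and $d$ is prime. Polynomial bounds for the whole torsion group when $d_0=1$ are due to Clark and Pollack \cite{CP} and were sharpened by Bourdon \cite{Bou}. All of these results use the Galois representations of elliptic curves over $\Q$.

\item For larger $d_0$ that approach needs a uniform open image theorem. Turcas \cite{Tur} deduces one from the Bombieri--Lang conjecture. He also reports an announcement by Alp\"oge, with proofs omitted, that the mod $p$ image of a non-CM curve over a field of degree $d_0$ contains $\mathrm{SL}_2(\mathbb{F}_p)$ once $p\gg d_0^4$. This would give a linear bound in the range $d_0\ll d^{1/4}$.
\end{enumerate}

Our main results are unconditional, and they allow $d_0$ to grow with $d$.

\begin{theorem}\label{main}
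For every $\eps>0$ there is a constant $c(\eps)$ with the following property. If $E(K)$ contains a point of prime order $p$, then
\[ p\le c(\eps)\max\bigl\{d\log 2d,\ (d\,d_0^3)^{1/2+\eps}\bigr\}. \]
\end{theorem}

\begin{theorem}\label{range}
Let $\eps>0$ and assume that $d_0\le d^{1/3-\eps}$. If $E(K)$ contains a point of prime order $p$, then $p\ll_\eps d\log 2d$.
\end{theorem}

Theorem \ref{range} is immediate from Theorem \ref{main}. By (1) it is best possible apart from the logarithm. We deduce both theorems from the following height bound, in which $h$ is the absolute logarithmic Weil height and $w$ is the Atkin--Lehner involution.

\begin{theorem}\label{height}
Let $\eps>0$ and let $p$ be a prime which is large in terms of $\eps$. Let $x$ be a non-cuspidal point of degree $r\le p^{1/2-\eps}$ on $X_0(p)$ such that $w(x)$ is not a Galois conjugate of $x$. Then
\[ h(j(x))\ll_\eps p\log p+r^3p^\eps. \]
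\end{theorem}

The closest published result is due to Parent \cite{Par}. Assuming Brumer's conjecture, he obtained the bound $O(p^5\log p)$ for $r=2$.

The proof goes as follows. If $p$ is much larger than $d\log d$, the method of Hindry and Silverman gives $h(j(E))\gg p^2/d$, so it suffices to prove Theorem \ref{height}. Let $D$ be the sum of the conjugates of a point $x$ of large height. The class of $D$ vanishes on the winding quotient, and we deduce that its N\'eron--Tate height is much smaller than that of $x$. This forces the conjugates of $x$ to have large intersection numbers with each other. It also means that the normal bundle of $D$ has small arithmetic degree, so that differentiating along $D$ costs very little. We can therefore evaluate sections on $X_0(p)\times X_0(p)$ along a thick neighbourhood of $D\times D$, and the slope inequality gives the bound.

Several ingredients are borrowed. Using the winding quotient to bound heights is Parent's idea. We use Mumford's gap principle \cite{Mum}, Vojta's application of arithmetic Riemann--Roch to the square of a curve \cite{Voj}, and Bost's slope method \cite{Bost}. Lemma \ref{nef} uses a variant of Edixhoven's characterisation of Hecke curves \cite{Edi}, and Lemma \ref{operator} uses a mollifier in the manner of Iwaniec and Sarnak \cite{IS}.

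\section{Notation and auxiliary results}

Throughout, $p$ is a large prime. Implied constants depend at most on $\eps$. We put $X=X_0(p)$. Its genus is $g=p/12+O(1)$, its Jacobian is $J$, and its cusps are $\infty$ and $\oo$, of widths $1$ and $p$. The Hecke algebra over $\Q$ is denoted by $\T$, and $\tr$ is the trace on $S_2(\Gamma_0(p))$.

The letter $f=\sum a_n(f)q^n$ runs over the normalised newforms in this space. An element $C\in\T\otimes\R$ is the same as a family of real eigenvalues $C_f$. We put $\|f\|^2=\int_X|f|^2\,dx\,dy$ and $\omega_f=1/(4\pi\|f\|^2)$. Recall that $w\in\T$ and that $L(f,1)=0$ if $w_f=1$.

For $p\nmid n$ let $T_n'=\sum_{e^2\mid n}\mu(e)T_{n/e^2}$ be the correspondence given by cyclic $n$-isogenies. By a \emph{Hecke curve} we mean one of the irreducible curves $T'_n$ or $wT'_n$ in $X\times X$. Its degree over either factor is written $\deg T$, and it is at least $n$.

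\begin{theorem}[Kolyvagin, Logachev \cite{KL}]\label{KL}
If $L(f,1)\ne0$, then the $f$-component of $J(\Q)\otimes\R$ is zero.
\end{theorem}

\begin{theorem}[Ribet \cite{Rib}]\label{Ribet}
We have $\operatorname{End}(J_{\overline\Q})\otimes\Q=\T$.
\end{theorem}

\begin{theorem}\label{forms}
Let $\delta_\square$ be the indicator function of the squares.
\begin{enumerate}
\item[(a)] \emph{(Trace formula, see \cite{SZ}.)} For $n<g$,
\[ \tr T_n=g\,\delta_\square(n)+O(n^{1+\eps}),\qquad \tr(wT_n)\ll(pn)^{1/2+\eps}. \]
\item[(b)] \emph{(Petersson, see \cite[Chapter 14]{IK}.)}
\[ \sum_f\omega_f\frac{a_m(f)a_n(f)}{\sqrt{mn}}=\delta_{mn}-2\pi\sum_{p\mid c}\frac{S(m,n;c)}{c}J_1\Bigl(\frac{4\pi\sqrt{mn}}c\Bigr). \]
\item[(c)] \emph{(Deshouillers, Iwaniec \cite{DI}.)} For all complex numbers $b_n$,
\[ \sum_f\omega_f\Bigl|\sum_{n\le N}b_n\frac{a_n(f)}{\sqrt n}\Bigr|^2\ll\Bigl(1+\frac{N^{1+\eps}}p\Bigr)\sum_{n\le N}|b_n|^2. \]
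\item[(d)] \emph{(Hoffstein, Lockhart \cite{HL}.)} We have $\omega_f\ll p^{-1+\eps}$.
\end{enumerate}
\end{theorem}

For a place $v$ of $K$ let $n_v$ be the local degree and $\Lambda_v$ the N\'eron function of $E$. Thus $\sum_vn_v\Lambda_v(Q)=0$ for every nonzero $Q\in E(K)_{tors}$. Put $j_v=\log^+|j(E)|_v$ for finite $v$, and $j_v=1+\log^+|j(E)|_v$ for infinite $v$.

\begin{theorem}[Hindry, Silverman \cite{HS88,HS99}, Elkies; see \cite{BP}]\label{neron}
The following hold with absolute constants.
\begin{enumerate}
\item[(a)] For distinct $Q_1,\dots,Q_m\in E(K)$, the sum $\sum_{a\ne b}\Lambda_v(Q_a-Q_b)$ is at least $-O(mj_v)$ if $v$ is finite, and at least $-O(mj_v+m\log m)$ if $v$ is infinite.
\item[(b)] For each $v$, the group $E(K)$ can be divided into $O(1)$ subsets such that $\Lambda_v(Q-Q')\gg j_v$ for distinct $Q,Q'$ in the same subset.
\item[(c)] If $v$ is finite, $j_v>0$, and $Q\neq O$ comes from a unit under Tate's uniformisation, then $\Lambda_v(Q)\ge j_v/12$.
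\end{enumerate}
\end{theorem}

\subsection*{Adelic line bundles}
We use adelic $\Q$-line bundles over $\Q$ in the sense of Zhang \cite{Zh95}, written additively. We write $\bar L(a)$ for $\bar L$ with its archimedean metric multiplied by $e^{-a}$. This adds $a$ to the height function $h_{\bar L}$. The space $H^0(k\bar L)$ carries the supremum norms, and $\chi$ denotes the arithmetic Euler characteristic of an adelically normed $\Q$-vector space. The integer $k$ is always large and sufficiently divisible.

\begin{theorem}[Yuan \cite{Yu08,Yu09}, Chen \cite{Chen}; see \cite{Mor} for adelic metrics]\label{volume}
On a projective surface over $\Q$, the arithmetic volume has the following properties.
\begin{enumerate}
\item[(a)] If $\bar A$ and $\bar B$ are nef, then $\avol(\bar A-\bar B)\ge\bar A^3-3\bar A^2\bar B$.
\item[(b)] If $\avol(\bar L)>0$ and $\eta>0$, then after a birational pullback $\bar L=\bar N+\bar R$, with $\bar N$ nef, $\bar R$ effective and $\bar N^3\ge\avol(\bar L)-\eta$.
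\end{enumerate}
\end{theorem}

\subsection*{The admissible pairing}
We recall the formalism of \cite{Zh93,Zh10}. For each place $v$ of $\Q$ let $\nu_v$ be the admissible probability measure on $X$. At infinity it is the average of the measures $\nu_f=|f|^2dx\,dy/\|f\|^2$. At a finite place it is supported on the reduction graph. The canonical bundle $\bar\omega$ and the diagonal $\bar\Delta$ carry admissible metrics, and hence so does every divisor on $X$. If $s_\Delta$ is the canonical section of $\bar\Delta$, then $G_v=-\log\|s_\Delta\|_v$ is the Green function of $\nu_v$. For a nonzero rational function $\phi$,
\begin{equation}\label{poisson}
\log|\phi(x)|_v=-\sum_z\operatorname{ord}_z(\phi)\,G_v(z,x)+\int\log|\phi|_v\,d\nu_v .
\end{equation}

Put $\kappa=\bar\omega^2/(4g-4)\ge0$ and $\bar\Omega=\bar\omega(-\kappa)/(2g-2)$. Then $\Omega$ has degree $1$ and $\bar\Omega^2=0$. We identify $x\in X(\overline\Q)$ with the class of $x-\Omega$ in $J(\overline\Q)\otimes\R$, and extend this linearly to divisors. The identification commutes with $w$. The N\'eron--Tate pairing is given by
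\begin{equation}\label{pairing}
\langle x,y\rangle=h_{\bar\Omega}(x)+h_{\bar\Omega}(y)-h_{\bar\Delta}(x,y),\qquad |x|^2=2g\,h_{\bar\Omega}(x)+\kappa ,
\end{equation}
and the elements of $\T$ are self-adjoint for it.

For $C\in\T$, pulling back the canonically metrised Poincar\'e bundle gives a bundle $\bar Z_C$ on $X\times X$ with height $\langle Cx,y\rangle$. It also gives a nef bundle $\bar\theta_C$ on $X$ with height $|Cx|^2$, degree $2\tr C^2$ and archimedean curvature $2\sum_fC_f^2\nu_f$. Subscripts $1,2$ on $\bar\Omega$ or on a divisor indicate pullback by the two projections. We have $\bar Z_1=\bar\Omega_1+\bar\Omega_2-\bar\Delta$ and $\bar\theta_1=(2g\bar\Omega)(\kappa)$. The Deligne pairings along the first projection are $\langle\bar Z_C,\bar\Omega_2\rangle=0$ and $\langle\bar Z_C,\bar Z_C\rangle=-\bar\theta_C$, and similarly for the second. Consequently
\begin{equation}\label{cube}
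\bar V=t(\bar\Omega_1+\bar\Omega_2)+\bar Z_C\quad\text{satisfies}\quad \bar V^3=\bar Z_C^3-6t\,\bar\Omega\cdot\bar\theta_C .
\end{equation}

\begin{theorem}\label{arakelov}
\begin{enumerate}
\item[(a)] \emph{(Zhang \cite{Zh95}.)} Infinitely many $x\in X(\overline\Q)$ satisfy $|x|^2\le2\kappa+1$.
\item[(b)] \emph{(Zhang \cite{Zh10}, Cinkir \cite{Cin}.)} The Gross--Schoen height $-\bar Z_1^3$ is at most $\frac{2g+1}{2g-2}\,\bar\omega^2$.
\item[(c)] \emph{(Michel, Ullmo \cite{MU}.)} We have $\bar\omega^2\ll p\log p$, and $(2g-2)\infty-\omega$ has N\'eron--Tate height $O(p^\eps)$.
\end{enumerate}
\end{theorem}

Since $\oo-\infty$ is torsion, (c) gives $\kappa\ll\log p$ and $|\oo|=|\infty|\ll p^{-1+\eps}$.

\section{Heights on $X_0(p)$}

Let $\rho$ be a conformal metric on $X(\C)$ which is hyperbolic outside fixed small neighbourhoods of the cusps and elliptic points, and comparable to the Euclidean metric of the standard local parameter inside them. A subgroup of $\mathrm{SL}_2(\mathbb{Z})$ has no short closed geodesics. So every point is the centre of a coordinate disc $|z|<1$ on which $\rho\asymp|dz|$. The mean value inequality on these discs shows that $g\nu_\infty$ is bounded by a constant times the area form of $\rho$. Thus the Abel--Jacobi map is $O(1)$-Lipschitz, and $\nu_\infty\ll dA/p$, where $dA$ is the hyperbolic area.

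At a finite place, a \emph{residue disc} is a connected component of the complement of the reduction graph in the analytic curve over $\C_v$.

\begin{lemma}\label{green}
\begin{enumerate}
\item[(a)] We have $G_v\ge-\gamma_v$, where $\gamma_v=0$ for $v\ne p,\infty$ and $0\le\gamma_p,\gamma_\infty\ll p^{-1}\log p$.
\item[(b)] We have $G_\infty(x,y)\le\log^+(1/\rho(x,y))+O(1)$. For finite $v\ne p$, the value $G_v(x,y)$ is $-\log|z(x)-z(y)|_v$ if $x,y$ lie in the same residue disc $|z|_v<1$, and $0$ otherwise. For $v=p$ this holds up to $O(\log p)$.
\item[(c)] We have $G_\infty(\oo,x)\ll p^{-1}(\log^+|j(x)|+\log p)$. On the reduction graph, $G_p(\oo,\cdot)\ll p^{-1}\log p$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a finite place, $G_v$ is the sum of the term described in (b) and the Green function of the reduction graph. For $v\ne p$ the graph is a point. For $v=p$ it has two vertices of genus $0$, joined by $g+1$ edges of length between $\log p$ and $3\log p$. Each edge has $\nu_p$-measure at most $1/g$. Let $u(x,y)\ge0$ be the Green function of the graph grounded at the vertex to which $\oo$ reduces. It is always $O(\log p)$, and it is $O(p^{-1}\log p)$ unless $x$ and $y$ lie inside the same edge. The Green function of $\nu_p$ is therefore
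\[ u(x,y)-\int u(x,\cdot)\,d\nu_p-\int u(\cdot,y)\,d\nu_p+\iint u\,d\nu_p\,d\nu_p=u(x,y)+O(p^{-1}\log p). \]
This proves all the claims at finite places.

At infinity, let $Y(x)\ge1$ be the maximum of $1$ and the invariant height of $x$ in the cusps, and put $X^\circ=\{Y\le2\}$. The hyperbolic heat kernel $K_s$ is positive, and $K_1(x,x)\ll Y(x)$. Let $A\asymp p$ be the total area. By Selberg's bound $\lambda_1\ge3/16$,
\[ |K_s(x,y)-A^{-1}|\ll e^{-s/6}\sqrt{Y(x)Y(y)}\qquad(s\ge1). \]
Put $G_{\rm hyp}=2\pi\int_0^\infty(K_s-A^{-1})\,ds$. Cutting the integral at $s=6\log(pY(x)Y(y))$ gives
\[ G_{\rm hyp}(x,y)\ge-O\bigl(p^{-1}\log(pY(x)Y(y))\bigr). \]
Since $G_{\rm hyp}(x,\cdot)$ has mean zero, it follows that
\begin{equation}\label{L1}
\int|G_{\rm hyp}(x,\cdot)|\,dA\ll\log(pY(x)).
\end{equation}
Cutting at $s=1$ instead gives $G_{\rm hyp}=\log^+(1/\rho)+O(1)$ on $X^\circ\times X^\circ$.

We have $G_\infty(x,y)=G_{\rm hyp}(x,y)-\psi(x)-\psi(y)+\int\psi\,d\nu_\infty$, where $\psi(x)=\int G_{\rm hyp}(x,\cdot)\,d\nu_\infty$. By \eqref{L1}, $G_\infty=G_{\rm hyp}+O(p^{-1}\log p)$ on $X^\circ\times X^\circ$. This gives (a) and (b) there. On the two cuspidal discs $\nu_\infty$ has a potential of size $O(1/p)$. So the maximum principle in each variable extends (a) and (b) to all of $X\times X$.

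For (c), let $\sigma$ be the uniform probability measure on the disc $|b-2|\le1$. Apply \eqref{poisson} to $j-b$, whose polar divisor is $\infty+p\,\oo$, and average over $b$. We get
\[ G_\infty(\infty,x)+p\,G_\infty(\oo,x)\le\log^+|j(x)|+O(1)+\int G_\infty(\cdot,x)\,d(j^*\sigma). \]
The measure $j^*\sigma$ is supported in $X^\circ$ and is $\ll dA$. Hence the last integral is $O(\log p)$ for $x\in X^\circ$ by \eqref{L1}, and for all $x$ by the maximum principle. Now (c) follows from (a).
\end{proof}

Lemma \ref{green}(a) and \eqref{pairing} give Mumford's inequality in the form
\begin{equation}\label{mumford}
\langle x,y\rangle\le\frac{|x|^2+|y|^2}{2g}+O\Bigl(\frac{\log p}p\Bigr)\qquad(x\ne y).
\end{equation}

\begin{lemma}\label{compare}
Every non-cuspidal $x\in X(\overline\Q)$ satisfies $h(j(x))\ll|x|^2+p^\eps$.
\end{lemma}

\begin{proof}
By \eqref{poisson} and Lemma \ref{green}(a),
\[ \log^+|j(x)|_v\le G_v(\infty,x)+p\,G_v(\oo,x)+(p+1)\gamma_v+\int\log^+|j|_v\,d\nu_v . \]
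The integral is $0$ at finite places and $O(1)$ at infinity. Sum over $v$ and average over the conjugates of $x$. By \eqref{pairing} and Theorem \ref{arakelov}(c), both $h_{\bar\Delta}(\infty,x)$ and $h_{\bar\Delta}(\oo,x)$ are $\ll(|x|^2+p^\eps)/p$.
\end{proof}

\begin{lemma}\label{theta}
For $C\in\T$ we have $\bar\Omega\cdot\bar\theta_C\ll p^{-1+\eps}\tr C^2$.
\end{lemma}

\begin{proof}
Both sides are quadratic in $C$, so we may rescale by a real number and assume that $\tr C^2=g$. Put $Q=\bar\Omega\cdot\bar\theta_C$. Then $\bar\theta_1\cdot\bar\theta_C=2g(Q+\kappa)\ge0$.

Let $\bar\oo$ be the cusp with its admissible metric, and let $\bar M$ be the restriction of $\bar Z_1$ to $\{\oo\}\times X$. Then $\bar\oo+\bar M=\bar\Omega(h_{\bar\Omega}(\oo))$, and therefore
\[ Q\le\bar\oo\cdot\bar\theta_C+\bar M\cdot\bar\theta_C+\kappa . \]
For rational $s$ the bundle $(\bar\theta_1+2s\bar M)(s^2|\oo|^2)$, whose height is $|x+s\oo|^2$, is nef. Intersecting it with $\bar\theta_C$ and taking the discriminant in $s$ gives
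\[ (\bar M\cdot\bar\theta_C)^2\le4g^2|\oo|^2(Q+\kappa)\ll p^\eps(Q+\kappa). \]
So it suffices to show that
\[ \bar\oo\cdot\bar\theta_C=|C\oo|^2+\sum_v\int G_v(\oo,\cdot)\,c_1(\bar\theta_C)_v \]
is $O(p^\eps)$. The first term is $O(1)$. At a finite place $c_1(\bar\theta_C)_v$ is a positive measure of mass $2g$ on the reduction graph. By Lemma \ref{green} the finite places contribute $O(\log p)$.

At infinity, by Lemma \ref{green}(c), it is enough to show that $\int\log^+|j|\,d\nu_f\ll p^\eps$ for each $f$. Expand $f$ at the two cusps, using $f|w=\pm f$. We obtain
\[ \int\log^+|j|\,d\nu_f\ll1+\frac p{\|f\|^2}\int_{1/p}^\infty y\sum_na_n(f)^2e^{-4\pi ny}\,dy\ll1+p\,\omega_f\sum_n\frac{a_n(f)^2}{n^2}e^{-n/p}. \]
This is $O(p^\eps)$ by Theorem \ref{forms}(d) and the bound $a_n(f)\ll n^{1/2+\eps}$.
\end{proof}

\section{The surface $X_0(p)\times X_0(p)$}

\begin{lemma}\label{nef}
Let $C\in\T$ and $t>0$. Assume that $\tr C^2\le t^2(\log p)^{-9}$, and that $\tr(CT)\ge-\frac t2\deg T$ for every Hecke curve $T$ with $\deg T<g$. Then the class $\frac t2(\Omega_1+\Omega_2)+Z_C$ on $X\times X$ is nef.
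\end{lemma}

\begin{proof}
Let $\Gamma$ be an irreducible curve over $\C$ which is not a fibre, with degrees $e_1,e_2$ over the two factors. By Theorem \ref{Ribet} it acts on $J$ as some $C_\Gamma\in\T$. Its intersection number with our class is $\frac t2(e_1+e_2)+2\tr(CC_\Gamma)$. By the Cauchy--Schwarz inequality, it suffices to prove that
\begin{equation}\label{negative}
\tr C_\Gamma^2\le8(\log p)^8e_1e_2
\end{equation}
unless $\Gamma$ is a Hecke curve of degree less than $g$.

We have $\Gamma^2=2e_1e_2-2\tr C_\Gamma^2$. The adjunction and Hurwitz formulas give $\Gamma^2\ge-(2g-2)\min(e_1,e_2)$. This proves \eqref{negative} if $\max(e_1,e_2)\ge g$. Assume from now on that $e_1,e_2<g$.

Let $\tilde\Gamma$ be an irreducible analytic component of the preimage of $\Gamma$ in $\mathbb{H}\times\mathbb{H}$. Let $\Pi$ be its stabiliser in $(\Gamma_0(p)/\pm1)^2$, and let $\mathcal S\supseteq\Pi$ be its stabiliser in $\mathrm{PGL}_2^+(\Q)^2$. The projections $\Pi_1,\Pi_2$ of $\Pi$ have index less than $g$ in $\Gamma_0(p)/\pm1$. Hence $\Pi_1$ fixes a point of $\mathbb{P}^1(\mathbb{F}_\ell)$ for at most $\log_2p$ primes $\ell\ne p$. Choose a prime $\ell\le(\log p)^2$ for which it fixes no such point.

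Suppose first that $\Gamma$ is not a component of $T\circ\Gamma\circ T$, either for $T=T'_\ell$ or for $T=T'_{\ell^2}$. For both choices,
\[ 0\le\Gamma\cdot(T\circ\Gamma\circ T)=2(\deg T)^2e_1e_2-2\tr(T^2C_\Gamma^2). \]
The eigenvalues of the two operators on $f$ are $a=a_\ell(f)$ and $a^2-\ell-1$, and $a^2+(a^2-\ell-1)^2\ge1$. Adding the two inequalities gives \eqref{negative}.

Otherwise $\mathcal S$ contains a pair $(\gamma_1,\gamma_2)$ in which $\gamma_1$ moves the standard vertex of the tree of $\mathrm{PGL}_2(\Q_\ell)$. We claim that $\mathcal S$ is not discrete in $\mathrm{PSL}_2(\R)^2$. If it were, then $\Pi$ would have finite index in it, because $\Pi\backslash\tilde\Gamma$ has finite area. The first projection of $\mathcal S$ would then have a finite orbit on the tree, and hence a fixed point. But by the choice of $\ell$, the only point fixed by $\Pi_1$ is the standard vertex. This proves the claim.

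The closure of $\mathcal S$ preserves $\tilde\Gamma$. Its Lie algebra is nonzero and stable under $\Pi$. It cannot contain a factor $\mathfrak{sl}_2(\R)$, because $\Gamma$ is not a fibre. As $\Pi_1$ and $\Pi_2$ are Zariski dense, it is the graph of an automorphism of $\mathfrak{sl}_2(\R)$. The corresponding group has only one orbit of real dimension at most $2$ in $\mathbb{H}\times\mathbb{H}$, namely the graph of an isometry. So $\tilde\Gamma$ is the graph of some $\gamma\in\mathrm{PSL}_2(\R)$. Since $\gamma$ conjugates $\Pi_1$ to $\Pi_2$, it lies in $\mathrm{PGL}_2^+(\Q)$. Since $e_1<p$, it normalises the Iwahori subgroup at $p$. Therefore $\Gamma$ is a Hecke curve.
\end{proof}

The metrics on the bundle $\bar V$ in \eqref{cube} need not be semipositive. One half of the arithmetic Hilbert--Samuel formula still holds.

\begin{lemma}\label{RR}
If $V=t(\Omega_1+\Omega_2)+Z_C$ is ample, then $\chi(H^0(k\bar V))\ge k^3\bar V^3/6+o(k^3)$.
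\end{lemma}

\begin{proof}
Since $V$ is ample, the claim is unchanged when $\bar V$ is replaced by $\bar V(a)$. We may therefore replace $\bar V$ by $\bar A(a)-\bar B$, where $\bar A$ and $\bar B$ are the nef bundles pulled back from $J\times J$ with heights
\[ \frac t{2g}\Bigl(|x|^2+\Bigl|y+\frac gtCx\Bigr|^2\Bigr)\qquad\text{and}\qquad\frac g{2t}|Cx|^2 . \]
Note that $\bar B$ is the pullback of a bundle $\bar B_0$ on the first factor. Put $\bar L_s=\bar A(a)-s\bar B$ for $0\le s\le1$. Choose $a>0$ so large that
\begin{itemize}
\item $\bar L_s^3\ge1$ for all $s$,
\item $a\deg B_0\ge\bar B_0^2$, and
\item $H^0(k\bar L_1)$ is spanned by sections of norm at most $1$ at all places.
\end{itemize}
By the last condition, $\chi(H^0(k\bar L_1))=k^3\avol(\bar L_1)/6+o(k^3)$. So we must show that $\avol(\bar L_1)\ge\bar L_1^3$.

Suppose that $\avol(\bar L_s)>0$, and write $\bar L_s=\bar N+\bar R$ as in Theorem \ref{volume}(b). Let $e\ge0$ be the degree of $R$ on a general fibre of the first projection. By the projection formula,
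\[ \bar L_s^2\bar B-\bar N^2\bar B=\bar R\bar N\bar B+\bar R\bar A\bar B+e\,(a\deg B_0-s\bar B_0^2)\ge0 . \]
Apply Theorem \ref{volume}(a) to $\bar N-u\bar B$ and let $\eta\to0$. We find
\[ \avol(\bar L_{s+u})\ge\avol(\bar L_s)-3u\,\bar L_s^2\bar B\qquad(u>0). \]
Start from $\avol(\bar L_0)\ge\bar L_0^3$ and iterate along a fine partition of $[0,1]$. By the first condition on $a$, the volume stays positive. In the limit,
\[ \avol(\bar L_1)\ge\bar L_0^3-3\int_0^1\bar L_s^2\bar B\,ds=\bar L_1^3.\qedhere \]
\end{proof}

In the rest of this section and in the next one, $D$ is the sum of the $r\le p$ Galois conjugates of a point $x\in X(\overline\Q)$. We put
\[ H=|x|^2,\qquad\alpha=\langle D,x\rangle=|D|^2/r\ge0, \]
and we assume that $H\ge p$. By \eqref{pairing}, the conormal bundle $-\bar D$ has height at most $\alpha$ at $x$.

Let $I_1,I_2$ be the ideal sheaves of $D_1=D\times X$ and $D_2=X\times D$. For $0\le a,b<n$ put
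\[ I_{a,b}=I_1^{a+1}+I_1^aI_2^b+I_2^n . \]
In lexicographic order these ideals filter $\mathcal O/(I_1^n+I_2^n)$. The graded pieces are the line bundles $\mathcal O(-aD_1-bD_2)$ on $D\times D$. The image of a section of $I_{a,b}$ in the graded piece is its \emph{leading coefficient}.

\begin{lemma}\label{local}
Let $\bar W=t'(\bar\Omega_1+\bar\Omega_2)+\bar Z_{C'}$, where $t'$ and the eigenvalues of $C'$ are $O(p)$. Let $s$ be a global section of $I_{a,b}\otimes kW$ over $\C_v$. At each point of $D\times D$, the norm of the leading coefficient of $s$ in $k\bar W-a\bar D_1-b\bar D_2$ is at most
\[ \|s\|_{v,\sup}\exp\bigl(c_v(k+(a+b)r\log p)\bigr). \]
Here $c_v=0$ for $v\ne p,\infty$, and $c_p,c_\infty=O(1)$.
\end{lemma}

\begin{proof}
Fix $(x,y)\in D\times D$. We choose discs around $x$ and $y$, with coordinates $z,z'$ vanishing at these points. For finite $v$ we take the residue discs. For $v=\infty$ we shrink the coordinate discs of Section 3 to radii in $[1/(2p),1/p]$, chosen so that the boundary circles are at distance $\gg p^{-2}$ from $D$.

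On the product of the two discs, $kW$ has a trivialising section with $\log$-norm $0$ if $v$ is finite and $O(k)$ if $v=\infty$. For finite $v$ this holds because the product maps into a residue class of the N\'eron model of $J\times J$. For $v=\infty$ it holds because the curvature of $\bar W$ comes from an invariant form of size $O(p)$ on $J\times J$, and the Abel--Jacobi map is $O(1)$-Lipschitz. We use this section to regard $s$ as a function.

Let $P(z)$ and $Q(z')$ be the monic polynomials whose roots are the points of $D$ in the two discs. Then
\[ s=P^{a+1}s_1+P^aQ^bs_2+Q^ns_3 \]
with $s_1,s_2,s_3$ analytic. The leading coefficient is $s_2(x,y)$ times the generator $P^aQ^b$. By Lemma \ref{green}(b), the norm of this generator at $(x,y)$ is $1$ for $v\ne p,\infty$, and at most $p^{O((a+b)r)}$ otherwise.

For finite $v$, Weierstrass division by $P$ and $Q$ gives $|s_2(x,y)|\le\sup|s|$. For $v=\infty$,
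\[ s_2(x,y)=\frac1{(2\pi i)^2}\oint\!\!\oint\frac{s}{P^aQ^b}\,\frac{dz}z\,\frac{dz'}{z'}, \]
and $|P|,|Q|\ge p^{-O(r)}$ on the boundary circles.
\end{proof}

The next lemma is the main inequality. Its important feature is that a derivative costs $\alpha$ and not $H$.

\begin{lemma}\label{slope}
Let $C$ and a rational $t\in[\sqrt p,p]$ satisfy the hypotheses of Lemma \ref{nef}. Let $\tau\in(0,\frac14]$ be rational, with $\tau r<t/2$. Assume that we are in one of the following cases:
\begin{enumerate}
\item[(i)] $Cw=-C$, $\mathcal P=D\times D$ and $\beta=0$;
\item[(ii)] $C=1$, $\mathcal P=\{(x,y)\in D\times D:x\ne y\}$ and $\beta=2\tau$.
\end{enumerate}
Then, with an absolute constant $c_1$,
\[ -\tau^2\sum_{(x,y)\in\mathcal P}\Bigl((1-\beta)\langle Cx,y\rangle+c_1\Bigl(\frac{tH}p+\tau\alpha+\tau r\log p\Bigr)\Bigr)\le t\,\bar\Omega\cdot\bar\theta_C-\frac{\bar Z_C^3}6+c_1\frac{t^3\log p}p . \]
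\end{lemma}

\begin{proof}
Let $\bar V=t(\bar\Omega_1+\bar\Omega_2)+\bar Z_C$ and $n=\tau k$. Let $\Sigma$ be the part of the scheme $nD\times nD$ which is supported on $\mathcal P$.

By Lemma \ref{nef}, both $V$ and $V-\tau D_1$ are ample. So $H^0(kV)$ surjects onto the sections of $kV$ on $nD\times X$. These surject onto the sections on $nD\times nD$, because $kV-nD_2$ has degree $k(t-\tau r)>2g$ on the fibres of the first projection. Hence
\[ \operatorname{res}\colon H^0(kV)\to H^0(\Sigma,kV) \]
is surjective. We bound $\chi$ on its kernel and on its image.

\emph{The kernel.} We claim that $h_{\bar V}\le m$ on a Zariski dense set, with $0\le m\ll tp^{-1}\log p$. Consider pairs of distinct points as in Theorem \ref{arakelov}(a). In case (i) we can arrange that $\langle Cx,y\rangle\le0$, by replacing $y$ with $wy$ if necessary. In case (ii) we use \eqref{mumford}. This proves the claim.

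By the product formula, every nonzero $s\in H^0(kV)$ now satisfies $\prod_v\|s\|_{v,\sup}\ge e^{-km}$. Since $V^2\le2t^2$, Minkowski's theorem gives
\[ \chi(\ker\operatorname{res})\le k^3mt^2+o(k^3). \]

\emph{The image.} Put $\bar W=\bar V+\beta\bar\Delta=(t+\beta)(\bar\Omega_1+\bar\Omega_2)+\bar Z_{(1-\beta)C}$. Filter $H^0(kV)$ by the conditions that $s$ lies in $I_{a,b}$ at the points of $\mathcal P$. By surjectivity, each of the $n^2$ graded pieces has dimension $\#\mathcal P$.

If $s$ lies in $I_{a,b}$ at the points of $\mathcal P$, then the section $s\cdot s_\Delta^{\beta k}$ of $kW$ lies in $I_{a,b}$ everywhere. Indeed, in case (ii) the section $s_\Delta^{2n}$ lies in $I_1^n+I_2^n$ at the diagonal points of $D\times D$. Taking the leading coefficient of $s\cdot s_\Delta^{\beta k}$ identifies the graded piece of index $(a,b)$ with $H^0(\mathcal P,kW-aD_1-bD_2)$. Lemmas \ref{green}(a) and \ref{local} bound the local norms of this map. So the Euler characteristic of the graded piece, with its quotient norms, is at most
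\[ \sum_{(x,y)\in\mathcal P}\bigl(k\,h_{\bar W}(x,y)+(a+b)\alpha+O(k+(a+b)r\log p)\bigr), \]
plus a constant independent of $k$, $a$ and $b$. Here $a+b\le2\tau k$, and $h_{\bar W}(x,y)\le(1-\beta)\langle Cx,y\rangle+O(tH/p)$.

The Euler characteristic is additive over the filtration up to $O(k^2\log k)$. Add the bounds above, divide by $k^3$, and compare with Lemma \ref{RR} and \eqref{cube}.
\end{proof}

\section{Points of degree $r\le p^{1/2-\eps}$ on $X_0(p)$}

We first construct an operator to which case (i) of Lemma \ref{slope} applies.

\begin{lemma}\label{operator}
There is $C\in\T\otimes\R$ with $Cw=-C$ such that
\begin{enumerate}
\item[(a)] $C$ acts on $J(\Q)\otimes\R$ as $(1-w)/2$;
\item[(b)] $\tr C^2\ll p^{1+\eps}$;
\item[(c)] $|\tr(CT)|\ll p^{1/2+\eps}\deg T$ for every Hecke curve $T$ with $\deg T<g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda$ be Liouville's function. For $m\le\sqrt p$ put
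\[ x_m=\sum_{l\le\sqrt p/m}\frac{\mu(l)\lambda(ml)}{ml}\ll\frac{\log p}m . \]
By M\"obius inversion, the sum of $x_m$ over the multiples $m\le\sqrt p$ of $e$ is $\lambda(e)/e$, for each $e\le\sqrt p$. Define
\[ M_f=\sum_{m\le\sqrt p}x_ma_m(f),\qquad C_f=\frac{1-w_f}2-\frac g2\,\omega_fL(f,1)M_f . \]
Then $Cw=-C$, and (a) follows from Theorem \ref{KL}. We shall use the formula
\begin{equation}\label{Lvalue}
L(f,1)=\sum_{n\ge1}\frac{a_n(f)}n\bigl(e^{-2\pi ny}-w_fe^{-2\pi n/(py)}\bigr)\qquad(y>0).
\end{equation}

(b) Take $y=p^{-1/2}$. By the Hecke relations,
\[ L(f,1)M_f=(1-w_f)\sum_{n\le p^{1+\eps}}b_n\frac{a_n(f)}n+O(1), \]
with $b_n\ll p^\eps$ independent of $f$. Theorem \ref{forms}(c) gives $\sum_f\omega_fL(f,1)^2M_f^2\ll p^{O(\eps)}$. Now (b) follows from Theorem \ref{forms}(d).

(c) We first show that
\begin{equation}\label{moment}
\sum_f\omega_fL(f,1)a_m(f)=1+O(mp^{-1+\eps})\qquad(m\le p^2).
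\end{equation}
The argument is Ellenberg's \cite{Ell}. Take $y=p^{-1-\eps}$ in \eqref{Lvalue}, so that the second sum is negligible, and apply Theorem \ref{forms}(b). The diagonal term is $e^{-2\pi my}=1+O(m/p)$. The rest is
\[ -8\pi^2m\sum_{p\mid c}\frac1{c^2}\sum_{n\ge1}S(m,n;c)\,\tilde J\Bigl(\frac{4\pi\sqrt{mn}}c\Bigr)e^{-2\pi ny},\qquad\tilde J(z)=\frac{J_1(z)}z . \]
The function $\tilde J$ has bounded variation on $(0,\infty)$. Summing geometric series shows that the partial sums of $S(m,n;c)$ over $n$ are $O(c\log c)$. So the inner sum is $O(c\log c)$. We use this for $c\le p^{10}$, and Weil's bound for larger $c$. This proves \eqref{moment}.

Let $n<g$. By \eqref{moment} and the relation $a_ma_n=\sum_{e\mid(m,n)}e\,a_{mn/e^2}$,
\[ \sum_f\omega_fL(f,1)M_fa_n(f)=\sum_{e\mid n,\ e\le\sqrt p}\lambda(e)+O(np^{-1/2+\eps})=\delta_\square(n)+O(np^{-1/2+\eps}). \]
In the last step we used $\sum_{e\mid n}\lambda(e)=\delta_\square(n)$; if $n>\sqrt p$, the missing divisors are absorbed by the error term. With Theorem \ref{forms}(a) this gives $\tr(CT_n)\ll np^{1/2+\eps}$, and (c) follows.
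\end{proof}

\begin{lemma}\label{small}
If $wD\ne D$, then $\alpha\ll rHp^{-1/2+\eps}$.
\end{lemma}

\begin{proof}
We may assume that $\eps$ is small. Let $t=\lfloor p^{1/2+\eps}\rfloor$. We may also assume that $\alpha\ge c_2rtH/p$, with $c_2$ a large absolute constant. In particular $\alpha\ge r\log p$.

The Galois orbits $D$ and $wD$ are disjoint, so \eqref{mumford} gives $\langle wD,D\rangle\le O(r^2H/p)$. Let $C\in\T$, with $Cw=-C$, be a close rational approximation to the negative of the operator in Lemma \ref{operator}. Then $C$ and $t$ satisfy the hypotheses of Lemma \ref{nef}. Since $D$ defines an element of $J(\Q)\otimes\R$, the number $\langle CD,D\rangle$ is close to $-\frac12(r\alpha-\langle wD,D\rangle)$. Hence
\[ \sum_{(x,y)\in D\times D}\langle Cx,y\rangle\le-\frac{r\alpha}3 . \]

The automorphism $w\times1$ takes $\bar Z_C$ to $-\bar Z_C$. Therefore $\bar Z_C^3=0$. By Lemma \ref{theta}, the right-hand side in Lemma \ref{slope} is then $O(p^{1/2+4\eps})$.

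Apply case (i) of that lemma with $\tau=c_3/r$, where $c_3$ is a small absolute constant. The terms involving $c_1$ add up to at most $r\alpha/6$. We obtain $\tau^2r\alpha/6\ll p^{1/2+4\eps}$. Thus
\[ \alpha\ll rp^{1/2+4\eps}\le rHp^{-1/2+4\eps}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{height}]
By Lemma \ref{compare} it suffices to bound $H=|x|^2$, and we may assume that $H\ge p$. Put $\delta=\eps/10$. By Lemma \ref{small}, for large $p$,
\[ \alpha+r\log p\le rHp^{-1/2+\delta}\le H/2 . \]

Take $C=1$ and $t=\lfloor p^{1/2+\delta}\rfloor$. The hypotheses of Lemma \ref{nef} hold by Theorem \ref{forms}(a), because the terms $g\delta_\square$ cancel in $\tr T'_n$ for $n>1$. By Theorem \ref{arakelov} and Lemma \ref{theta}, the right-hand side in Lemma \ref{slope} is $O(p\log p)$.

We apply case (ii) of that lemma with a rational $\tau\asymp\min\{1,\,p^{1/2-\delta}r^{-2}\}$, taking the implied constant small. We have
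\[ (1-\beta)\sum_{(x,y)\in\mathcal P}\langle x,y\rangle=(1-\beta)\,r(\alpha-H)\le-\frac{rH}4 . \]
The terms involving $c_1$ add up to at most
\[ c_1r^2\bigl(Hp^{-1/2+\delta}+\tau rHp^{-1/2+\delta}\bigr)\le\frac{rH}8 . \]
Hence $\tau^2rH\ll p\log p$. This says that $H\min\{r,\,p^{1-2\delta}r^{-3}\}\ll p\log p$, and so $H\ll p\log p+r^3p^\eps$.
\end{proof}

\section{$[K:\Q]=d$, $[\Q(j):\Q]=d_0$}

In this section $P\in E(K)$ is a point of prime order $p$, and $x$ is the point $(E,\langle P\rangle)$ of $X$. We assume that
\begin{equation}\label{large}
p\ge c_0\,d\log p,
\end{equation}
where $c_0$ is large in terms of $\eps$. If \eqref{large} fails, then $p\ll d\log2d$ and there is nothing to prove.

\begin{lemma}\label{tall}
The number $j(E)$ is not an algebraic integer, and $h(j(E))\gg p^2/d$.
\end{lemma}

\begin{proof}
We follow the method of \cite{HS99}. Write $h=h(j(E))$ and fix a place $v$. By Theorem \ref{neron}(b), there are $\gg p$ multiples of $P$ whose differences all satisfy $\Lambda_v\gg j_v$. Sum the N\'eron functions over these differences and over all places. The total is zero. Using Theorem \ref{neron}(a) at the places other than $v$, we get
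\begin{equation}\label{oneplace}
n_vj_v\ll\frac dp\,(h+\log p).
\end{equation}

For infinite $v$ we have $j_v\ge1$. So \eqref{large} and \eqref{oneplace} give $h\ge\log p$. Applying \eqref{oneplace} to the infinite place with the largest $j_v$, we see that the infinite places contribute at most $h/4$ to $h$.

Next, sum over the differences of all the multiples of $P$, and use parts (a) and (c) of Theorem \ref{neron}. This shows that the finite places at which $j_v>0$ and $P$ comes from a unit contribute $O(h/p)$ to $h$.

Hence there is a finite place $v$ with $j_v>0$ at which $P$ does not come from a unit. Tate's uniformisation is defined over an at most quadratic extension of $K_v$, so $p$ divides $\operatorname{ord}_vj(E)$. Thus $n_vj_v\ge p\log2$, and \eqref{oneplace} gives $h\gg p^2/d$.
\end{proof}

\begin{lemma}\label{orbit}
The point $w(x)$ is not a Galois conjugate of $x$, and the degree $r$ of $x$ is at most $60d_0$.
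\end{lemma}

\begin{proof}
Let $v$ be a place above $p$. The curve $E$ becomes semistable over an extension of $K_v$ with absolute ramification index at most $6d<p-1$. Over such a field the formal group has no point of order $p$. So either the reduction is ordinary and $\langle P\rangle$ is \'etale, or it is multiplicative and $\langle P\rangle\ne\mu_p$. Thus all conjugates of $x$ reduce modulo $p$ to smooth points of the component containing $\oo$. Since $w$ exchanges the two components, the first claim follows.

By Lemma \ref{tall}, $j(E)\ne0,1728$. So $E$ is a quadratic twist of a curve $E'$ defined over $\Q(j(E))$. Let $G\subseteq\mathrm{GL}_2(\mathbb{F}_p)$ be generated by $-1$ and the image of the mod $p$ representation of $E'$. The pair $\pm P$ corresponds to a pair $\pm P'$ in $E'[p]$ whose $G$-orbit has at most $d/d_0<p$ elements. The orbit of the line $\langle P'\rangle$ has $r/d_0$ elements.

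If $G$ contains an element of order $p$, this element fixes every member of the orbit of $\pm P'$. They all lie on one line, and $r=d_0$.

Otherwise, either the projective image of $G$ has order at most $60$, and we are done, or the intersection $G_0$ of $G$ with a Cartan subgroup has index at most $2$ in $G$. If that Cartan subgroup preserves $\langle P'\rangle$, then $r\le2d_0$. If it does not, then $P'$ has trivial stabiliser in $G_0$. In that case
\[ \frac d{d_0}\ge\frac{\#G_0}2\ge\#\det G_0\ge\frac{p-1}{2d_0}, \]
which contradicts \eqref{large}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $r>p^{1/2-\eps}$. Since $r\le d$ and $r\le60d_0$, we have $dd_0^3\gg r^4>p^{2-4\eps}$.

Suppose that $r\le p^{1/2-\eps}$. By Lemma \ref{orbit} we can apply Theorem \ref{height} to $x$. Together with Lemma \ref{tall} it gives
\[ \frac{p^2}d\ll p\log p+d_0^3p^\eps . \]
The implied constant does not depend on $c_0$. So if $c_0$ is large enough, \eqref{large} allows us to drop the term $p\log p$, and $p^{2-\eps}\ll dd_0^3$.

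In both cases $p^{2-4\eps}\ll dd_0^3$. As $\eps$ is arbitrary, the theorem follows.
\end{proof}

\noindent Remark: We have not proved the expected linear bound for all elliptic curves. When $K=\Q(j(E))$, Theorem \ref{main} gives only $p\ll_\eps d^{2+\eps}$, and we have treated only points of prime order. The term $r^3$ in Theorem \ref{height}, and with it the exponent $1/3$, comes from the Gross--Schoen height $-\bar Z_1^3$ in the last application of Lemma \ref{slope}.

\end{document}
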